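\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\vep}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The supersymmetry breaking transition for the $\cN=1$ Wess--Zumino model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two dimensional $\cN=1$ Wess--Zumino model without ultraviolet cutoff, on a circle whose length tends to infinity.
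At weak coupling a superpotential with $n\geq 1$ critical points, all nondegenerate, gives $n$ states of exponentially small energy and a uniform gap above them, whatever the Witten index.
For the cubic superpotential we deduce the supersymmetry breaking phase transition predicted by Witten in 1982.
\end{abstract}

\section{Introduction}

The $\cN=1$ Wess--Zumino model describes a real scalar field $\phi$ and a Majorana field $\psi$ in two dimensions. It is specified by a polynomial $W$, the superpotential, and has the formal Euclidean action
\be
\int \Big( \tfrac12 |\nabla\phi|^2+\tfrac12 W'(\phi)^2+\tfrac12\bar\psi\big(\gamma\cdot\nabla+W''(\phi)\big)\psi\Big).
\ee
On a circle of length $\ell$ let $E_1(\ell)\leq E_2(\ell)\leq\cdots$ be the energy levels. Supersymmetry fixes the zero of energy. The order parameter in infinite volume is the vacuum energy density
\be \label{e}
e=\lim_{\ell\to\infty}E_1(\ell)/\ell ,
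\ee
and supersymmetry is called spontaneously broken if $e>0$.

The basic example is $W(u)=\frac13u^3+au$. Its index $\Tr(-1)^Fe^{-\beta H}$ vanishes, so nothing forces a state of zero energy on the circle. Witten \cite{Wit82} argued that supersymmetry is nevertheless restored in infinite volume when the potential has two deep wells. Thus one expects
\be \label{goal}
e(a)=0\quad\textrm{for } a\ll0,\qquad\qquad e(a)>0\quad\textrm{for } a\gg0 .
\ee
Our purpose is to prove this. The first half is the difficult one, since it asserts that all nonperturbative contributions to $e$ cancel exactly.

There is extensive numerical evidence for (\ref{goal}); see \cite{BDCF04}, \cite{WW12}, \cite{SW14}. In \cite{BDCF04} the broken phase of a lattice model is detected by exact finite volume lower bounds on $e$, which are evaluated numerically. Continuum models on a fixed circle were constructed by Jaffe, Lesniewski and Weitsman \cite{JLW87}, \cite{JLW88}. The closest results in infinite volume are those of Janowsky and Weitsman \cite{JW91a}, \cite{JW91b}, who treated weakly coupled $\cN=2$ models by a multiphase cluster expansion. There all the vacua have the same fermion parity and the index is not zero. We know of no earlier proof of (\ref{goal}).

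We use no cluster expansion. All the analysis takes place on tori of fixed size, where as the coupling goes to zero the partition function becomes a sum of Gaussian terms, one for each critical point of $W$. We then double the torus repeatedly, using the symmetry between space and time. The idea of obtaining a gap by such a doubling comes from OpenAI's proof of the Haldane gap \cite{OAI26}. Grover \cite{Gro26} extended it to lattice fermions and to several vacua related by a symmetry.

Here the vacua need not be related by any symmetry, and we must also find the exact value of their energy. The doubling has an unstable direction: the total energy of the low states, measured in units of $1/\ell$, is multiplied by four at each step. We show that the commutator of the supercharge with an order parameter keeps this quantity bounded on all scales. It therefore has to tend to zero. This is proposition \ref{prop}, and it leads to theorem \ref{thm2} for general superpotentials and to (\ref{goal}) in theorem \ref{thm3}.

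\section{Statement of results}

\subsection{the model}

We allow $N$ components. Let $W$ be a real polynomial on $\bbR^N$ of degree $d+1\geq2$, put $p=\nabla W$, and assume
\be \label{growth}
|p(u)|\geq c|u|^d-C .
\ee
This is automatic for $N=1$. Throughout, $c,C$ are positive constants whose values may vary, and $\la u\ra=1+|u|$.

On $\bbR/\ell\bbZ$ take $N$-component real fields $\phi,\pi,\psi_+,\psi_-$ with $[\pi_a(x),\phi_b(y)]=-i\delta_{ab}\delta(x-y)$ and $\{\psi_{s,a}(x),\psi_{s',b}(y)\}=\delta_{ss'}\delta_{ab}\delta(x-y)$. Given a cutoff $\ka\geq2$ we retain only the Fourier modes with $|k|\leq d\ka$. Fix a smooth even function $0\leq\rho\leq1$, equal to one on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Let $\rho_\ka$ be the Fourier multiplier $\rho(k/\ka)$ and $\phi_\ka=\rho_\ka\phi$.

The only renormalization is Wick ordering of the superpotential, with respect to mass one on the line. For a coupling constant $0<g\leq1$ define
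\be \label{V}
V(\phi)=g^{-1}e^{-\frac12c_\ka\Delta_\phi}\,p(g\phi),\qquad M_{ab}=\pa_aV_b,\qquad
c_\ka=\frac1{4\pi}\int\frac{\rho(k/\ka)^2}{\sqrt{k^2+1}}\,dk .
\ee
A larger coupling can be absorbed in $W$. With $V,M$ evaluated at $\phi_\ka(x)$, the supercharge, Hamiltonian and momentum are
\be
\begin{split}
Q=&\int\Big(\psi_+\cdot(\pi+\phi')+\psi_-\cdot V\Big)dx,\\
H=&\int\Big(\tfrac12|\pi|^2+\tfrac12|\phi'|^2+\tfrac12|V|^2+\tfrac i2\psi_+\cdot\psi_+'-\tfrac i2\psi_-\cdot\psi_-'-i(\rho_\ka\psi_+)\cdot M\psi_-\Big)dx,\\
P=&\int\Big(\pi\cdot\phi'+\tfrac i2\psi_+\cdot\psi_+'+\tfrac i2\psi_-\cdot\psi_-'\Big)dx .
\end{split}
\ee
Thus $H$ is a Schr\"odinger operator in finitely many variables with a confining matrix valued polynomial potential. Its eigenfunctions are Schwartz functions and $e^{-\beta H}$ is trace class. Let $\Gamma$ be the fermion parity, normalized to be $+1$ on the ground state of the free model $V(\phi)=\phi$. Since $V(\phi_\ka)$ has no modes beyond $d\ka$, the commutation relations give exactly
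\be \label{algebra}
Q^2=H+P,\qquad [Q,P]=[Q,H]=0,\qquad Q\Gamma=-\Gamma Q .
\ee
We write $E_1^\ka(\ell)\leq E_2^\ka(\ell)\leq\cdots$ for the eigenvalues of $H$, with multiplicity.

As an auxiliary object we use the operator $H'$ given by the same formula as $H$ with antiperiodic fermi fields. We add to it a constant, independent of $V$, such that for $V=0$ the nonconstant modes have ground state energy $-N\pi/4\ell$. The parity $\Gamma$ is normalized as before.

\subsection{the flow}

Fix a real function $F\in C_c^\infty(\bbR^N)$ with $|F|\leq1$, and define the order parameter
\be
O=F\Big(g\int_0^1\phi_\ka(x)\,dx\Big).
\ee
We will see that the following limits exist as $\ka\to\infty$ (the last for $\ell\geq2$):
\be \label{ARI}
A(\ell,\beta)=\lim\Tr e^{-\beta H'},\qquad R(\ell,\beta)=\lim\Tr e^{-\beta H},\qquad I(\ell,\beta)=\lim\Tr\big(\Gamma Oe^{-\beta H}\big).
\ee
If there are $n$ vacua of zero energy and a gap, then $A$ and $R$ should be near $n$ on large tori. We measure the deviation at scale $L$ by
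\be
\vep(L)=\max_{\ell,\beta\in\{L,2L,3L\}}\max\big\{|A(\ell,\beta)-n|,\ |R(\ell,\beta)-n|\big\}.
\ee
Control at one scale gives control at all larger scales. Here $E_j(\ell)=\lim_\ka E_j^\ka(\ell)$.

\begin{prop} \label{prop}
There are constants $\vep_*,C_*>0$ depending only on $n\geq1$ and $F$ with the following property. Suppose that $g\leq\vep_*$, and that for some $L\geq1$
\be
\vep(L)\leq\vep_*,\qquad |I(2L,2L)-n|\leq\vep_* .
\ee
Then for every integer $k\geq0$ and $2^kL\leq\ell\leq2^{k+1}L$,
\be \label{concl}
E_n(\ell)\leq\big(C_*\vep(L)\big)^{2^k},\qquad \exp\big(-2^kL\,E_{n+1}(\ell)\big)\leq\big(C_*\vep(L)\big)^{2^k}.
\ee
\end{prop}

\subsection{the theorems}

The first theorem defines the quantities of interest at any coupling.

\begin{thm} \label{thm1}
Assume (\ref{growth}) and $0<g\leq1$. The limits $E_j(\ell)=\lim_{\ka\to\infty}E^\ka_j(\ell)$ exist in $[0,\infty]$. The limit $e$ in (\ref{e}) exists and is finite.
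\end{thm}

We will not need to exclude infinite values of $E_j$; such terms are simply absent from all sums.

\begin{thm}[weak coupling] \label{thm2}
Assume (\ref{growth}).
\begin{enumerate}
\item Suppose that $W$ has exactly $n\geq1$ critical points and that they are nondegenerate. Let $m_*$ be the least absolute value of an eigenvalue of the Hessians at these points, and let $0<\gamma<m_*$. There are $g_0,L$ such that for $g\leq g_0$ and all $\ell\geq L$
\be
0\leq E_1(\ell)\leq\dots\leq E_n(\ell)\leq e^{-\gamma\ell/2},\qquad E_{n+1}(\ell)\geq\gamma .
\ee
In particular $e=0$.
\item Suppose that $W$ has no critical point, so that $\mu\equiv\min|p|^2>0$. Then for all $\ell\geq1$
\be
E_1(\ell)/\ell\ \geq\ \frac{\mu}{2g^2}-C\Big(\log\frac2g\Big)^C .
\ee
In particular $e>0$ for small $g$.
\end{enumerate}
\end{thm}

\begin{thm}[phase transition] \label{thm3}
Let $N=1$, $g=1$ and $W(u)=\frac13u^3+au$. Then $\sqrt{e(a)}$ is a Lipschitz function of $a\in\bbR$. There is an $a_-<0$ such that
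\be
e(a)=0\quad\textrm{for all }a\leq a_-,\qquad\qquad \lim_{a\to+\infty}e(a)/a^2=\tfrac12 .
\ee
For $a\leq a_-$ the levels $E_1(\ell),E_2(\ell)$ tend to zero exponentially in $\ell$, while $E_3(\ell)\geq|a|^{1/2}$ for all $\ell\geq1$.
\end{thm}

\section{proof of theorem \ref{thm1}}

The methods of this section are those of Nelson for $P(\phi)_2$ (see \cite{Sim74}), of Seiler and Simon for the Yukawa model \cite{Sei75}, \cite{SS76}, and of \cite{JLW88}, \cite{JLW89}. The use of space-time symmetry to study the energy density goes back to Guerra \cite{Gue72}. We give the construction in full because we need all spin structures, the exact normalization, and uniformity in $g$.

Let $T$ be the torus with coordinates $z=(x,t)$ and periods $(\ell,0)$, $(\tau,\beta)$. Let $\si=(\si_1,\si_2)$ be the signs acquired by the fermi fields along these periods. We study
\be
Z_\ka^{+-}(T)=\Tr\big(e^{-i\tau P}e^{-\beta H}\big),\quad Z_\ka^{++}(T)=\Tr\big(\Gamma e^{-\beta H}\big),\quad
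Z_\ka^{--}(T)=\Tr e^{-\beta H'},\quad Z_\ka^{-+}(T)=\Tr\big(\Gamma e^{-\beta H'}\big),
\ee
with $\tau=0$ except in the first case. Constants in this section may depend on $T$.

For one application it is convenient to replace the prefactor $g^{-1}$ in (\ref{V}) by $h^{-1}$, where $g\leq h\leq1$. We do so through section \ref{exchange}. The bounds are uniform in $g,h,\ka$, and in $p$ as long as its coefficients are bounded and (\ref{growth}) holds with fixed constants.

\subsection{the fermion integral}

Let $X$ be the $N$-component massless free field on $T$ with zero average. Its covariance $G$ satisfies $-\Delta G=\delta-|T|^{-1}$. Expectations are denoted $\bbE$. The operator $\rho_\ka$ acts in $x$ only. The field $X_\ka=\rho_\ka X$ is continuous, and has the Lipschitz covariance $G_\ka=\rho_\ka^2G$. We put $\phi_\ka=u/g+X_\ka$ with $u\in\bbR^N$, and $V_\ka=V(\phi_\ka)$, $M_\ka=M(\phi_\ka)$.

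Consider $\mathbb C^N$-valued functions with boundary condition $\si$. Let $\Pi$ be the projection on constants, so $\Pi=0$ unless $\si=(+,+)$. Let $\pa_\pm=\pa_t\pm i\pa_x$ and let $S_\pm=\pa_\pm^{-1}(1-\Pi)$. The kernels $S_\pm(z)$ are odd, complex conjugate to each other, and smooth away from the origin. Near the origin $S_\pm(z)-[2\pi(t\pm ix)]^{-1}$ is smooth. For an operator $B$ with transpose $B^t$ define
\be
\cD(B)=\begin{pmatrix}\pa_+&-iB\\ iB^t&\pa_-\end{pmatrix},\qquad \cD_0=\cD(\Pi),\qquad
\cD_0^{-1}=\begin{pmatrix}S_+&-i\Pi\\ i\Pi&S_-\end{pmatrix}.
\ee
Fix $2<r\leq3$ with $r(d-1)<2d$. With $J=(1-\Delta)^{1/4}$ and the Schatten norm $\|\cdot\|_r$ put
\be
\|B\|_*=\|J^{-1}BJ^{-1}\|_r,\qquad K(B)=J\cD_0^{-1}\big(\cD(B)-\cD_0\big)J^{-1},\qquad \bar B=\Pi(B-1)\Pi .
\ee
In appendix \ref{A} we construct an entire function $\Pf$ on the Banach space with norm $\|\cdot\|_*$ such that $\Pf(\Pi)=1$ and
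\be \label{pf}
\Pf(B)^2={\det}_3\big(1+K(B)\big)\,e^{2\tr\bar B-\tr\bar B^2},\qquad |\Pf(B)|\leq\exp\big(C+C\|B\|_*^r\big).
\ee

\begin{lem} \label{MS}
There is a constant $\cN_\ka\neq0$, independent of $V$, such that
\be \label{rep}
Z^\si_\ka(T)=\cN_\ka\,g^{-N}\int\bbE\,w_\ka\ du,\qquad w_\ka=e^{-U_\ka}\Pf(\rho_\ka M_\ka),
\ee
where with $\cK_\ka=(\rho_\ka^2S_+)S_-$
\be \label{U}
U_\ka=\frac12\int_T|V_\ka|^2-\frac12\int_T\int_T\cK_\ka(z-z')\,\tr\big(M_\ka(z)M_\ka(z')\big).
\ee
The double integral is bounded in absolute value by $C\log\ka\,\|M_\ka\|_{L^2}^2$.
\end{lem}

\begin{proof}
By the Feynman--Kac formula the trace is a constant times $g^{-N}\int du\,\bbE\big[e^{-\frac12\int|V_\ka|^2}\,\Xi\big]$. Here $\Xi$ is the corresponding trace, over the finite dimensional fermion space, of the time ordered exponential of $-\frac12\int\psi\cdot\mathsf h(t)\psi\,dt$. The matrix $\mathsf h(t)$ is given by $\pa_t+\mathsf h(t)=\cD(B)$ on the modes $|k|\leq d\ka$, with $B=\rho_\ka M_\ka$. On the other modes $B$ and $B^t$ vanish.

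The time ordered exponential is a lift to the spin group of the monodromy $\Theta$ of $\pa_t+\mathsf h(t)$; we include the translation by $\tau$ in both. The character formula for the spin representation gives $\Xi^2=\pm\det(1-\si_2\Theta)$. Under a variation of $M_\ka$, wherever $\cD=\cD(B)$ is invertible, Duhamel's formula gives
\be
\delta\log\det(1-\si_2\Theta)=\int_0^\beta\tr\big(\cD^{-1}(t,t)\,\delta\mathsf h(t)\big)dt .
\ee
The jump of the kernel on the diagonal does not matter since $\tr\delta\mathsf h=0$. On the other hand $\delta\log\det_2(1+K)=\Tr\big((\cD^{-1}-\cD_0^{-1})\delta\mathsf h\big)$. Only the off-diagonal blocks of $\cD_0^{-1}$ contribute here, and they give $\delta(2\tr\bar B)$. Hence $\Xi^2$ is a constant multiple of $\det_2(1+K)e^{2\tr\bar B}$. Now
\be
{\det}_2(1+K)={\det}_3(1+K)\,e^{-\frac12\Tr K^2},\qquad \tfrac12\Tr K^2=\tr\bar B^2+\Tr(S_+BS_-B^t).
\ee
Since $S_\pm$ are odd, $\Tr(S_+BS_-B^t)$ is minus the double integral in (\ref{U}). Taking square roots of these entire functions of $M_\ka$ gives (\ref{rep}). The constant is nonzero because $\Xi\neq0$ for $M_\ka=1$.

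In $\Tr(S_+BS_-B^t)$ both $S_\pm$ may be restricted to spatial momenta at most $d\ka$. The sum of $|k|^{-2}$ over the nonzero space-time momenta in this strip is at most $C\log\ka$. The last assertion follows by taking Hilbert--Schmidt norms.
\end{proof}

The same formula holds with bounded functions of $\phi$ inserted in the trace.

\subsection{cancellation of divergences}

For a multi-index $\al$ let $X_\ka^\al$ be the Wick monomial of the components of $X_\ka$, ordered with respect to $G_\ka$ and divided by $\al!$. It is zero if $\al$ has a negative entry.

Put $\gamma_\ka=G_\ka(0)-c_\ka$. This is $\rho_\ka^2(G-G')$ evaluated at the origin, where $G'$ is the kernel of $(1-\Delta)^{-1}$ on the plane. As $G-G'$ is $C^1$ near the origin and $\rho_\ka^2$ has a rapidly decreasing kernel, $\gamma_\ka=\gamma_\infty+\mathcal O(\ka^{-1})$ with $\gamma_\infty=(G-G')(0)$. Taylor's formula gives
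\be \label{coef}
V_\ka=\sum_\al V_\al X_\ka^\al,\qquad (M_\ka)_{ab}=\sum_\al V_{\al,b}X_\ka^{\al-e_a},\qquad
V_\al=h^{-1}g^{|\al|}\big(\pa^\al e^{\frac12g^2\gamma_\ka\Delta}p\big)(u).
\ee
Since $M_\ka$ is symmetric,
\be \label{UY}
U_\ka=\frac12\sum_{\al,\al'}V_\al\cdot V_{\al'}\,Y^\ka_{\al\al'},\qquad
Y^\ka_{\al\al'}=\int X_\ka^\al X_\ka^{\al'}-\sum_a\int\!\!\int\cK_\ka(z-z')X_\ka^{\al-e_a}(z)X_\ka^{\al'-e_a}(z').
\ee
The random variables $Y^\ka_{\al\al'}$ do not depend on $p,g,h,u$.

\begin{lem} \label{chaos}
For $|\al|,|\al'|\leq d$ there are limits $Y^\infty_{\al\al'}$, $X^\al_\infty$ such that for $s\geq2$ and $\ka'\leq\ka\leq\infty$
\be
\big(\bbE|Y^\ka_{\al\al'}-Y^{\ka'}_{\al\al'}|^s\big)^{1/s}+\big(\bbE\|X^\al_\ka-X^\al_{\ka'}\|_*^s\big)^{1/s}\leq Cs^d\ka'^{-c}.
\ee
The limits are real, and their definition is invariant under isometries of the plane acting on $T,\si,X$.
\end{lem}

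\begin{proof}
\textbf{A.} By Wick's theorem and the identity $\sum_a1/(\nu-e_a)!=|\nu|/\nu!$,
\be \label{wick}
Y^\ka_{\al\al'}=\sum_\nu\frac1{\nu!}\int\!\!\int b^\ka_{|\nu|}(z-z'):\!X_\ka^{\al-\nu}(z)X_\ka^{\al'-\nu}(z')\!:\ ,\qquad
b_l^\ka=G_\ka(0)^l\,\delta-l\,\cK_\ka G_\ka^{l-1}.
\ee
Here $b_0^\ka=\delta$. For $l\geq1$ both terms in $b_l^\ka$ diverge, and we exhibit the cancellation by an integration by parts.

Let $\theta$ be a smooth radial function, supported in a small disc and equal to one near the origin. Then $\pa_-(\theta S_-)=\delta+\chi$ with $\chi$ smooth. Also $\zeta=S_++\theta\pa_-G$ is smooth, where the second term is extended with boundary condition $\si$. Put $\zeta_\ka=\rho_\ka^2S_++\theta\pa_-G_\ka$. Then $\cK_\ka=(\zeta_\ka-\theta\pa_-G_\ka)S_-$, and the product rule gives
\be \label{ibp}
b^\ka_l=\pa_-\big(\theta S_-G_\ka^l\big)-\chi\,G_\ka^l-l\,\zeta_\ka S_-G_\ka^{l-1}.
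\ee
Define $b_l$ by the same formula with $G,\zeta$ in place of $G_\ka,\zeta_\ka$. We claim that the Fourier coefficients satisfy
\be \label{bhat}
|\hat b_l(k)|\leq C\la k\ra^{1/2},\qquad|\hat b^\ka_l(k)-\hat b_l(k)|\leq C\ka^{-c}\la k\ra^{1/2}.
\ee

For small $\epsilon>0$ we have $|1-\rho(k_1/\ka)|\leq C\ka^{-\epsilon}\la k\ra^\epsilon$, and on a two dimensional lattice
\be \label{conv}
\la k\ra^{-\lambda}*\la k\ra^{-2+\epsilon}\leq C\la k\ra^{-\lambda+\epsilon}\qquad(\epsilon<\lambda<2).
\ee
The coefficients of $\theta S_-$ are $\mathcal O(\la k\ra^{-1})$ and those of $G$ are $\mathcal O(\la k\ra^{-2})$. So (\ref{bhat}) holds for the first term of (\ref{ibp}). By Hausdorff--Young, the powers of $G_\ka$ converge at a power rate in every $L^s$, $s<\infty$, which takes care of the second term.

For the third term write $\zeta_\ka=\rho_\ka^2\zeta+[\theta,\rho_\ka^2]\pa_-G$. Because $\hat\theta$ decreases rapidly, the commutator has coefficients bounded by $C\ka^{-1}\la k\ra^{-1}\la k_1/\ka\ra^{-2}$. Their $\ell^{3/2}$ norm is $\mathcal O(\ka^{-2/3})$, so $\|\zeta_\ka-\zeta\|_{L^3}\leq C\ka^{-2/3}$. As $S_-\in L^{7/4}$, the third term converges at a power rate in $L^1$. This proves (\ref{bhat}).
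\medskip

\noindent\textbf{B.} Define $Y^\infty_{\al\al'}$ by (\ref{wick}) with $b_l$ and $X$. We bound the second moment of a term in (\ref{wick}) by the squared norm of its unsymmetrized kernel. By (\ref{conv}) the result is at most
\be
C\sum_k|\hat b(k)|^2\la k\ra^{-7/4}\la k\ra^{-7/4},
\ee
which is finite by (\ref{bhat}). This bound leaves room for a factor $\la k_i\ra^{\epsilon}$ on each field momentum $k_i$. In a difference of two cutoffs we change $b$, or the factors $\rho$, one at a time, and each change gains $\ka'^{-c}$. Higher moments follow from hypercontractivity: a polynomial of degree $m$ in a Gaussian field satisfies $\|\cdot\|_{L^s}\leq(s-1)^{m/2}\|\cdot\|_{L^2}$ \cite{Sim74}.

Next let $f=X_\ka^\al-X_{\ka'}^\al$, and let $f_j$ be its part with $2^j\leq\la k\ra<2^{j+1}$. By (\ref{conv}), $\bbE|f_j(z)|^2\leq C\ka'^{-2\epsilon}2^{2d\epsilon j}$. Take $d\epsilon<\frac12-\frac1r$. The bound on $\|f\|_*$ then follows from (\ref{KSS}) in appendix \ref{A}, Minkowski's inequality and hypercontractivity.
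\medskip

\noindent\textbf{C.} Pair $b_l$ with a test function $f$, remove the disc $|z|\leq\epsilon$, and integrate by parts. This gives
\be
\la b_l,f\ra=\lim_{\epsilon\to0}\Big(\frac1{2\pi\epsilon}\oint_{|z|=\epsilon}G^lf\,ds-l\int_{|z|>\epsilon}|S_+|^2G^{l-1}f\Big).
\ee
This is real and refers to no preferred direction. The same is true of the Wick powers of $X$.
\end{proof}

We now define $U_\infty$, $M_\infty$ by (\ref{coef}), (\ref{UY}) and put $w=e^{-U_\infty}\Pf(M_\infty)$.

\subsection{stability}

\begin{lem} \label{nelson}
Let $\mu=\min|p|^2\geq0$. Then
\be \label{stab}
\big(\bbE|w_\ka|^2\big)^{1/2}\leq\exp\Big(C\big(\log(2/h)\big)^C-\frac{|T|\mu}{2h^2}-c|u|^2\Big),
\ee
and $w$ satisfies the same bound. Moreover $\int\bbE|w_\ka-w|\,du\to0$. The convergence persists if $w_\ka$ is formed with a sequence of polynomials of degree $d$ tending to $p$.
\end{lem}

\begin{proof}
For $2\leq\ka'\leq\ka$ let $\Omega_{\ka'}$ be the event $|U_\ka-U_{\ka'}|+\|M_\ka-M_{\ka'}\|_*\leq1$. On this event, by (\ref{pf}), lemma \ref{MS} and (\ref{KSS}),
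\be \label{path}
\log|w_\ka|\leq-\int_T\Big(\tfrac12|V_{\ka'}|^2-C\log\ka'\,\big(1+|M_{\ka'}|^r\big)\Big).
\ee
Put $v=g\phi_{\ka'}(z)$. Since $c_{\ka'}\leq C\log\ka'$ and $g\leq h$, the definition of $V$ gives
\be
|V_{\ka'}|^2\geq h^{-2}|p(v)|^2-C(\log\ka')^d\la v\ra^{2d-2},\qquad|M_{\ka'}|\leq C(\log\ka')^d\la v\ra^{d-1}.
\ee
We use $h^{-2}|p|^2\geq(h^{-2}-1)\mu+|p|^2$, then (\ref{growth}) and $r(d-1)<2d$. It follows that the integrand in (\ref{path}) is at least $\mu/2h^2+c|v|^2-C(\log\ka')^C$. The average of $v$ over $T$ is $u$. Therefore
\be \label{onOm}
\log|w_\ka|\leq C(\log\ka')^C-|T|\mu/2h^2-c|u|^2\qquad\textrm{on }\Omega_{\ka'} .
\ee

The coefficients $V_\al$ are bounded by $C\la u\ra^d/h$, and they change by at most $C\la u\ra^d/h\ka'$ between the two cutoffs. By lemma \ref{chaos} the variable defining $\Omega_{\ka'}$ has $L^s$ norm at most $Cs^d(\la u\ra/h)^{2d}\ka'^{-c}$. Choose $\ka_0$ to be a large fixed power of $2\la u\ra/h$. Chebyshev's inequality, optimized in $s$, shows that for $\ka'\geq\ka_0$ the complement of $\Omega_{\ka'}$ has probability at most $C\exp(-c\ka'^{c})$.

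Now decompose according to the first $j\geq0$ for which $\Omega_{\ka'}$ occurs with $\ka'=\min(2^j\ka_0,\ka)$. There is such a $j$, since $\Omega_\ka$ always occurs. By (\ref{onOm}),
\be
e^{|T|\mu/h^2+2c|u|^2}\,\bbE|w_\ka|^2\leq e^{C(\log\ka_0)^C}+C\sum_{j\geq1}\exp\Big(C\big(\log 2^j\ka_0\big)^C-c\big(2^{j-1}\ka_0\big)^c\Big).
\ee
The sum is bounded. A power of $\log\la u\ra$ is absorbed by reducing the coefficient of $|u|^2$. This proves (\ref{stab}).

Since $\rho_\ka\to1$ strongly and commutes with $J$, we have $\|\rho_\ka M_\ka-M_\infty\|_*\to0$ in probability. Hence $w_\ka\to w$ in probability for each $u$, also when the coefficients of $p$ vary and converge. The remaining assertions follow from (\ref{stab}).
\end{proof}

\subsection{exchange of space and time} \label{exchange}

\begin{lem} \label{sym}
The constants $\cN_\ka$ have a limit $\cN\neq0$, and so $Z_\ka^\si(T)$ converges to
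\be \label{replim}
Z^\si(T)=\cN g^{-N}\int\bbE\,w\ du .
\ee
Both $\cN$ and $w$ are invariant under rotation of a rectangular torus through a right angle, which interchanges $(\ell,\si_1)$ and $(\beta,\si_2)$. For $\si=(+,-)$ they are invariant under $x\to-x$, which reverses $\tau$.
\end{lem}

\begin{proof}
By lemma \ref{chaos}, $U_\infty$ is invariant and $M_\infty$ is a covariantly defined symmetric matrix field. A rotation multiplies $\pa_\pm$ by $e^{\pm i\omega}$. This replaces $\cD$ by $S\cD S$ with $S=\mathrm{diag}(e^{i\omega/2},e^{-i\omega/2})$. The reflection interchanges $\pa_+$ and $\pa_-$, which for $B=B^t$ is conjugation by $\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$. In either case $K(B)$ changes by a similarity. So $\Pf(B)^2$ is invariant for symmetric $B$. So is $\Pf(B)$, by analyticity on the line joining $\Pi$ to $B$.

To treat $\cN_\ka$ apply (\ref{rep}) to $V(\phi)=\phi$. The integral converges by lemma \ref{nelson}. Its limit is not zero, because $U_\infty$ is real and $\cD(1)$ is invertible. By appendix \ref{B} the left side has a nonzero limit with the stated symmetries.
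\end{proof}

We record a scaling relation for $g=h=1$. Changing the unit of length shows that $\lambda H$, for length $\lambda\ell$ and cutoff $\ka/\lambda$, is unitarily equivalent to $H$ for length $\ell$ and cutoff $\ka$ with $V$ multiplied by $\lambda$. Since $c_\ka-c_{\ka/\lambda}\to(\log\lambda)/2\pi$, the last statement of lemma \ref{nelson} gives
\be \label{scale}
R(\lambda\ell,\lambda\beta;p)=R(\ell,\beta;p_\lambda),\qquad p_\lambda=\lambda\exp\Big(\frac{\log\lambda}{4\pi}\Delta\Big)p .
\ee

\begin{lem} \label{nonzero}
$R(\lambda,\lambda)\neq0$ for small $\lambda$.
\end{lem}

\begin{proof}
Absorb the coupling in $p$ and use (\ref{scale}) with $\ell=\beta=1$. We regard the model $p_\lambda$ as the one with $h=1$, $g=\lambda^{1/d}$ and polynomial $p_\lambda(u/g)$. As $\lambda\to0$ this polynomial tends to the top homogeneous part $p_d$ of $p$. So (\ref{growth}) and (\ref{stab}) hold uniformly. In (\ref{coef}) we have $V_0\to p_d(u)$, and $V_\al\to0$ for $\al\neq0$. Also $\Pf(0)=1$, since here $\Pi=0$. Hence $g^NR(\lambda,\lambda)\to\cN\int e^{-|p_d(u)|^2/2}du\neq0$.
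\end{proof}

\subsection{the spectrum}

From now on $h=g$. Write $F(v)=\int\tilde F(\xi)e^{i\xi\cdot v}d\xi$, and let $C_F$ be the larger of $\|\tilde F\|_{L^1}$ and $\sup|\nabla F|$. The next lemma contains everything that proposition \ref{prop} uses about the model.

\begin{lem} \label{spec}
The limits (\ref{ARI}) exist. The eigenvalues of $H$ and $H'$ have limits $E_j(\ell)\in[0,\infty]$ and $E_j'(\ell)\in(-\infty,\infty]$. There are numbers $s_j(\ell)=\pm1$, $f_j(\ell)\in[-1,1]$ and $|f'_j(\ell)|\leq C_F$ such that
\begin{align}
A(\ell,\beta)&=\sum_je^{-\beta E'_j(\ell)}=A(\beta,\ell), \label{D1}\\
R(\ell,\beta)&=\sum_je^{-\beta E_j(\ell)}=\sum_js_j(\beta)e^{-\ell E'_j(\beta)}, \label{D2}\\
I(\ell,\beta)&=\sum_jf_j(\ell)e^{-\beta E_j(\ell)}=\sum_jf'_j(\beta)e^{-(\ell-1)E_j(\beta)}\qquad(\ell\geq2). \label{D3}
\end{align}
If $\ell\geq2$, $E_n(\ell)<E_{n+1}(\ell)$, and $f_j(\ell)\geq\frac12$ for all $j\leq n$, then
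\be \label{D4}
\ell E_n(\ell)\leq C_F^2\,g^2 .
\ee
\end{lem}

\begin{proof}
\textbf{A.} Choose an orthonormal basis $\Psi_j$ of joint eigenvectors of $H,P,\Gamma$, with energies $E_j^\ka$ and momenta $q_j^\ka\in(2\pi/\ell)\bbZ$. By (\ref{algebra}), $E^\ka_j+q^\ka_j\geq0$. We can arrange that whenever this number is positive, $Q\Psi_j=(E_j^\ka+q_j^\ka)^{1/2}\Psi_{j'}$ for another basis vector $\Psi_{j'}$. This vector has the same energy and the opposite parity.

By lemma \ref{sym}, $\sum_je^{-\beta E_j^\ka}$ converges as $\ka\to\infty$ for every $\beta>0$. In particular $e^{-\beta E^\ka_j/2}\leq C/j$, so the tails of these sums are uniformly small. We may therefore take limits term by term along a subsequence on which all the $E^\ka_j$ converge. By uniqueness of Laplace transforms the limits do not depend on the subsequence. The same argument applies to $H'$. Let $s_j$ be subsequential limits of the parities of its eigenvectors. Then (\ref{D1}) and (\ref{D2}) are the rotation symmetry of lemma \ref{sym}.
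\medskip

\noindent\textbf{B.} The functions $\tau\mapsto Z_\ka^{+-}=\sum_je^{-i\tau q_j^\ka-\beta E_j^\ka}$ are uniformly bounded and converge pointwise. Hence their Fourier coefficients converge in $\ell^2$. It follows that $q^\ka_j$ stays bounded whenever $E_j<\infty$, and along a subsequence it has a limit $q_j$. By lemma \ref{sym}, $\sum_je^{-i\tau q_j-\beta E_j}$ is even in $\tau$ for all $\beta$. So the set of pairs $(E_j,q_j)$ is symmetric under $q\to-q$. Together with $E_j+q_j\geq0$ this gives $E_j\geq|q_j|\geq0$.
\medskip

\noindent\textbf{C.} The variable $\int_0^1X_\ka(x,0)dx$ converges in mean square to $\bar X=\int_0^1X(x,0)dx$. So
\be \label{Irep}
I(\ell,\beta)=\cN g^{-N}\int\bbE\big[w\,F(u+g\bar X)\big]du,\qquad\si=(+,+).
\ee
Let $f_j$ be a subsequential limit of $f_j^\ka=\la\Psi_j,\Gamma O\Psi_j\ra$. This gives the first sum in (\ref{D3}).

After the rotation $\bar X$ becomes $\int_0^1X(0,t)dt$, which is again the limit of its cutoff versions. The Feynman--Kac formula on the circle of length $\beta$ now gives
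\be
I(\ell,\beta)=\lim_{\ka\to\infty}\Tr\big(\Gamma O'e^{-(\ell-1)H}\big),\qquad O'=\int\tilde F(\xi)\,e^{-H+ig\xi\cdot\phi_\ka(0)}\,d\xi .
\ee
The added potential is imaginary, so $\|O'\|\leq C_Fe^{-E_1^\ka(\beta)}$. Since $E_1\geq0$, we get the second sum in (\ref{D3}).
\medskip

\noindent\textbf{D.} Let $\bar O$ be the average of $O$ over all translations of the circle. Since $\Psi_j$ is an eigenvector of $P$, we have $f_j^\ka=\la\Psi_j,\Gamma\bar O\Psi_j\ra$. Now $[Q,\bar O]=-i\int\psi_+\cdot\rho_\ka\eta\,dx$, where
\be
\eta(x)=\frac g\ell\int_{x-1}^x(\nabla F)\Big(g\int_y^{y+1}\phi_\ka\Big)dy,\qquad|\eta(x)|\leq\frac{C_Fg}\ell .
\ee
The anticommutation relations give $\|[Q,\bar O]\|^2\leq\frac12\sup_\phi\|\eta\|^2_{L^2}\leq C_F^2g^2/2\ell$. On the other hand, for a pair $j,j'$ as in part A,
\be
\big|\la\Psi_{j'},[Q,\bar O]\Psi_j\ra\big|=(E_j^\ka+q_j^\ka)^{1/2}\,|f_j^\ka+f^\ka_{j'}| .
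\ee
Assume the hypotheses of (\ref{D4}). For $j\leq n$ and large $\ka$ we also have $j'\leq n$, so $\liminf(f_j^\ka+f_{j'}^\ka)\geq1$. Hence $E_j+q_j\leq C_F^2g^2/2\ell$ for $j\leq n$; for a vector with no partner this is trivial. By part B we can choose $j\leq n$ with $E_j=E_n$ and $q_j\geq0$. This proves (\ref{D4}).
\end{proof}

\subsection{the energy density}

By lemma \ref{nonzero}, $E_1(\lambda)<\infty$ for small $\lambda$, and so $R(\lambda,\beta)>0$ for every $\beta$. Thus the second series in (\ref{D2}) is not identically zero as a function of $\ell$. Its exponents form a discrete set, so it has a leading nonvanishing term as $\ell\to\infty$. Hence
\be
\varphi(\beta)=-\lim_{\ell\to\infty}\ell^{-1}\log R(\ell,\beta)
\ee
exists and is finite. For $\beta>1$ we have $e^{-\beta E_1(\ell)}\leq R(\ell,\beta)\leq e^{-(\beta-1)E_1(\ell)}R(\ell,1)$. Let $\underline e,\overline e$ be the lower and upper limits of $E_1(\ell)/\ell$. Then
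\be
\frac{\varphi(\beta)}\beta\leq\underline e\leq\overline e\leq\frac{\varphi(\beta)-\varphi(1)}{\beta-1}\leq\frac{\beta\underline e-\varphi(1)}{\beta-1}.
\ee
Both limits are finite, and letting $\beta\to\infty$ shows that they agree. Theorem \ref{thm1} is proved.

\section{The two phases}

\subsection{a fixed torus} \label{fixed}

Let $W$ be as in the first part of theorem \ref{thm2}, with critical points $v_1,\dots,v_n$ and Hessians $m_1,\dots,m_n$. Let $Z^\si_m$ be the partition function of the free model $V(\phi)=m\phi$. We divide the functional integral into a negligible large field part and a nearly Gaussian small field part. This is a standard device at weak coupling in a fixed volume; compare section 4 of \cite{Dim20}.

\begin{lem} \label{semi}
On a fixed rectangular torus, as $g\to0$,
\be
Z^\si\to\sum_{i=1}^nZ^\si_{m_i},\qquad I\to\sum_{i=1}^nF(v_i)\,\mathrm{sgn}\det m_i .
\ee
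\end{lem}

\begin{proof}
We use (\ref{replim}) and (\ref{Irep}). Let $\mathcal S$ be the event that $|\bar X|$ and all the $|Y^\infty_{\al\al'}|$, $\|X^\al_\infty\|_*$ are at most $g^{-1/5}$.
\medskip

\noindent\textbf{A.} (large fields) By lemma \ref{chaos} and hypercontractivity the complement of $\mathcal S$ has probability at most $C\exp(-cg^{-c})$. By the Schwarz inequality and (\ref{stab}) its contribution is at most
\be
Cg^{-N}\exp\big(C(\log(2/g))^C-cg^{-c}\big)\to0 .
\ee

On $\mathcal S$ we use (\ref{coef}) and (\ref{UY}). We have $Y^\infty_{00}=|T|$, and $Y^\infty_{\al\al'}=0$ for $|\al|+|\al'|=1$ because $X$ has zero average. In the other terms $|V_\al\cdot V_{\al'}|\leq C\la u\ra^{2d-2}$. Also $\|M_\infty\|_*\leq C\la u\ra^{d-1}$. Hence by (\ref{pf})
\be
\log|w|\leq-|T|\,|p(u)|^2/2g^2+Cg^{-1/5}\la u\ra^{2d}.
\ee
If $u$ is at distance at least $g^{4/5}$ from every $v_i$, then nondegeneracy and (\ref{growth}) give $|p(u)|\geq cg^{4/5}\la u\ra^d$. For small $g$ we then have $|w|\leq\exp(-cg^{-2/5}\la u\ra^{2d})$. This contribution also tends to zero.
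\medskip

\noindent\textbf{B.} (small fields) There remain the regions $u=v_i+gy$, $|y|\leq g^{-1/5}$, on $\mathcal S$. Here $g^{-N}du=dy$ and
\be
V_0=m_iy+\mathcal O(g^{3/5}),\qquad V_{e_a}=m_ie_a+\mathcal O(g^{4/5}),\qquad V_\al=\mathcal O(g)\quad(|\al|\geq2).
\ee
The leading terms are exactly the coefficients of the free model $V(\phi)=m_i\phi$ with constant mode $y$. Let $U^{(i)}$ and $w^{(i)}$ be the action and weight of that model. Then
\be
U_\infty=U^{(i)}+\mathcal O(g^{1/5}),\qquad\|M_\infty-m_i\|_*=\mathcal O(g^{4/5}).
\ee
Since $\cD(m_i)$ is invertible, $\Pf(m_i)\neq0$. So $w/w^{(i)}\to1$ uniformly in the region, and likewise $F(u+g\bar X)\to F(v_i)$. The weight $w^{(i)}$ is integrable and independent of $g$, and the regions exhaust the whole space. The constant $\cN$ is the same for all models. The result follows by dominated convergence, and from $Z_m^{++}=\mathrm{sgn}\det m$, which is proved in appendix \ref{B}.
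\end{proof}

\subsection{one doubling}

In this section and the next, constants depend only on $n$ and $C_F$.

\begin{lem} \label{elem}
Let $x_1\geq x_2\geq\dots\geq0$, and suppose $|\sum_jx_j^s-n|\leq\vep$ for $s=1,2,3$, with $\vep$ sufficiently small. Then
\be
\sum_{j>n}x_j\leq C\vep,\qquad\sum_{j\leq n}(x_j-1)^2\leq C\vep,\qquad\Big|\sum_jx_j^s-n\Big|\leq C\vep\quad(1\leq s\leq6).
\ee
\end{lem}

\begin{proof}
We have $\sum_jx_j(1-x_j)^2\leq4\vep$. Let $n'$ be the number of $x_j>\frac12$. Then $\sum_{j>n'}x_j\leq16\vep$ and $\sum_{j\leq n'}(x_j-1)^2\leq8\vep$. The sum $\sum_j(2x_j-x_j^2)$ is therefore $n'+\mathcal O(\vep)$. It is also $n+\mathcal O(\vep)$, so $n'=n$. The case $s=1$ now gives $\sum_{j\leq n}(x_j-1)=\mathcal O(\vep)$. The last bound follows by expanding $x_j^s$ to second order at $1$.
\end{proof}

Define the scaled energy of the low states and their total order parameter by
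\be
\eta(\ell)=\ell\sum_{j\leq n}E_j(\ell)\geq0,\qquad\Phi(\ell)=\sum_{j\leq n}f_j(\ell).
\ee

\begin{lem} \label{double}
Let $L\geq1$ and let $\vep=\vep(L)$ be sufficiently small. Then
\begin{align}
\eta(\ell)+\sum_{j>n}e^{-LE_j(\ell)}&\leq C\vep &&(L\leq\ell\leq6L), \label{a}\\
\vep(2L)&\leq9\eta(2L)+C\vep^2, \label{b}\\
|\eta(4L)-4\eta(2L)|&\leq C\vep^2, \label{c}\\
|\Phi(\ell)-I(2L,2L)|&\leq C\vep &&(2L\leq\ell\leq6L). \label{d}
\end{align}
\end{lem}

\begin{proof}
Put $x_j(\ell)=e^{-LE_j(\ell)}$ and $x'_j(\ell)=e^{-LE'_j(\ell)}$. We use lemma \ref{elem} three times.

First apply it to both sequences for $\ell=L,2L,3L$. It gives $A,R=n+\mathcal O(\vep)$ on $\{L,2L,3L\}\times[L,6L]$.

By the symmetry of $A$ we can now apply it to $x'_j(\beta)$ for every $\beta\in[L,6L]$. Thus $\sum_{j>n}x'_j(\beta)\leq C\vep$, the first $n$ terms are near one, and $A=n+\mathcal O(\vep)$ on $[L,6L]^2$. Moreover $\sum_js_j(\beta)x_j'(\beta)=R(L,\beta)=n+\mathcal O(\vep)$. This forces $s_j(\beta)=1$ for $j\leq n$. By (\ref{D1}) and (\ref{D2}), on $[L,6L]^2$,
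\be \label{AR}
|R(\ell,\beta)-A(\ell,\beta)|\leq2\sum_{j>n}x_j'(\beta)^{\ell/L}\leq2(C\vep)^{\ell/L}.
\ee

In particular $R=n+\mathcal O(\vep)$ there, and lemma \ref{elem} applies to $x_j(\ell)$ for every $\ell\in[L,6L]$. It gives $\sum_{j>n}x_j\leq C\vep$ and $\sum_{j\leq n}(1-x_j)\leq C\vep$. Since $E_j\geq0$, each term of the last sum is nonnegative. So $LE_j\leq C\vep$ for $j\leq n$, and (\ref{a}) follows.

Now let $\ell,\beta\in[2L,6L]$. The states with $j>n$ contribute $\mathcal O(\vep^2)$ to $R$, and we expand the other terms to first order. With (\ref{AR}) this gives
\be \label{lin}
A(\ell,\beta),\ R(\ell,\beta)=n-(\beta/\ell)\,\eta(\ell)+\mathcal O(\vep^2).
\ee
Hence $A(\ell,2L)=A(2L,\ell)$ implies $\eta(\ell)=(\ell/2L)^2\eta(2L)+\mathcal O(\vep^2)$. The case $\ell=4L$ is (\ref{c}), and substitution in (\ref{lin}) gives (\ref{b}).

Finally $\ell-1\geq L$, so (\ref{D3}) and (\ref{a}) give
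\be
I(\ell,\beta)=\Phi(\ell)+\mathcal O(\vep)=\sum_{j\leq n}f'_j(\beta)+\mathcal O(\vep).
\ee
The last sum does not depend on $\ell$. Taking $\beta=2L$ gives (\ref{d}).
\end{proof}

\subsection{iteration}

\noindent\textit{Proof of proposition \ref{prop}}. Put $L_k=2^kL$, $\vep_k=\vep(L_k)$ and $\eta_k=\eta(L_k)$. Choose $\vartheta$ small, and then $\vep_*$ small compared with $\vartheta$. We first show by induction that
\be \label{ind}
\vep_0+\dots+\vep_k\leq\vartheta\qquad\textrm{for all }k .
\ee

This holds for $k=0$. If it holds for $k$, lemma \ref{double} applies at the scales $L_0,\dots,L_k$. By (\ref{d}) we have $|\Phi(L_1)-n|\leq C\vep_*$, and $|\Phi(L_{i+2})-\Phi(L_{i+1})|\leq C\vep_i$ for $i\leq k$. Hence
\be
\Phi(L_{k+2})\geq n-C\vartheta\geq n-\tfrac12 .
\ee
As $f_j\leq1$, each of $f_1(L_{k+2}),\dots,f_n(L_{k+2})$ is at least $\frac12$. By (\ref{a}), $E_n(L_{k+2})<E_{n+1}(L_{k+2})$. So (\ref{D4}) applies and gives
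\be \label{apriori}
\eta_{k+2}\leq nC_F^2\vep_*^2 .
\ee
Summing (\ref{c}) over the scales $L_0,\dots,L_k$ gives
\be
3(\eta_1+\dots+\eta_{k+1})\leq\eta_{k+2}+C\vartheta^2 .
\ee
Summing (\ref{b}) then gives $\vep_0+\dots+\vep_{k+1}\leq\vep_*+C(\vep_*^2+\vartheta^2)\leq\vartheta$. Thus (\ref{ind}) and (\ref{apriori}) hold for all $k$.

Put $\bar\vep_k=\sup_{i\geq k}\vep_i\leq\vartheta$. By (\ref{c}), $\eta_{k+1}\leq\frac14\eta_{k+2}+C\vep_k^2$. The sequence $\eta_k$ is bounded, so we may iterate this inequality indefinitely towards larger scales. The result is $\eta_{k+1}\leq C\bar\vep_k^2$. Then (\ref{b}) gives
\be
\bar\vep_{k+1}\leq C_1\bar\vep_k^2,
\ee
with $C_1$ independent of $\vartheta$. We may assume $C_1\vartheta\leq\frac12$. Then $\bar\vep_1\leq\frac12\bar\vep_0$, and so $\bar\vep_0=\vep_0$. For any $C_*\geq C_1$ it follows that $C_*\vep_k\leq(C_*\vep_0)^{2^k}$. With $C_*$ large enough, (\ref{concl}) is now a consequence of (\ref{a}) at the scale $L_k$. \qed

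\subsection{the phase transition}

\noindent\textit{Proof of theorem \ref{thm2}}. For the first part choose $F$ with $F(v_i)=\mathrm{sgn}\det m_i$. This fixes $\vep_*$ and $C_*$. By lemma \ref{semi} and (\ref{freebound}), for each $L\geq1$,
\be
\lim_{g\to0}I(2L,2L)=n,\qquad\lim_{g\to0}\vep(L)\leq CL^{1/2}e^{-m_*L}.
\ee
Since $\gamma<m_*$, we can fix $L$ so large that the last bound is less than both $\vep_*$ and $e^{-\gamma L}/C_*$. For small $g$ proposition \ref{prop} then applies, with $C_*\vep(L)\leq e^{-\gamma L}$. For $2^kL\leq\ell\leq2^{k+1}L$ it gives $E_{n+1}(\ell)\geq\gamma$ and $E_n(\ell)\leq e^{-\gamma2^kL}\leq e^{-\gamma\ell/2}$.

For the second part use $\sum x_j^s\leq(\sum x_j)^s$ for $s\geq1$, once in each direction. For $\ell,\beta\geq1$, (\ref{D1}) and (\ref{D2}) give
\be
e^{-\beta E_1(\ell)}\leq R(\ell,\beta)\leq A(\ell,\beta)\leq A(\ell,1)^\beta\leq A(1,1)^{\ell\beta}.
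\ee
By (\ref{replim}) and (\ref{stab}), $\log A(1,1)\leq-\mu/2g^2+C(\log(2/g))^C$. \qed
\bigskip

\noindent\textit{Proof of theorem \ref{thm3}}. Here $p(u)=u^2+a$. By (\ref{scale}), $E_j(\lambda\ell;p)=\lambda^{-1}E_j(\ell;p_\lambda)$, where $p_\lambda(u)=\lambda\big(u^2+a+\frac1{2\pi}\log\lambda\big)$. Take
\be
\lambda=\frac g2,\qquad a=\pm\frac1{g^2}+\frac1{2\pi}\log\frac2g .
\ee
Then $p_\lambda(u)=g^{-1}p_\pm(gu)$ with $p_\pm(u)=\frac12(u^2\pm1)$. As $g\to0$ these values of $a$ cover neighborhoods of $\pm\infty$.

The polynomial $p_-$ has two simple zeros, and $m_*=1$. The first part of theorem \ref{thm2} with $\gamma=\frac12$ gives $e(a)=0$ and the exponential decay of $E_1,E_2$. It also gives $E_3(\ell)\geq1/g\geq|a|^{1/2}$ for $\ell\geq gL/2$, which includes all $\ell\geq1$ when $g$ is small.

The polynomial $p_+$ has $\mu=\frac14$. The second part of theorem \ref{thm2} gives, as $a\to+\infty$,
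\be \label{lower}
e(a)\geq\lambda^{-2}\,\frac{1-o(1)}{8g^2}=(1-o(1))\,\frac{a^2}2 .
\ee

Changing $a$ to $a'$ adds to $Q$ the operator $(a'-a)\int\psi_-dx$, whose norm is $D=|a'-a|\sqrt{\ell/2}$. By part B of the proof of lemma \ref{spec}, there are eigenvectors for the parameter $a$ whose energies tend to $E=E_1(\ell;a)$ and whose momentum is $q\leq0$. Use them as trial vectors for $H=Q^2-P$ with parameter $a'$. This gives
\be
E_1(\ell;a')\leq\big(\sqrt{E+q}+D\big)^2-q\leq\big(\sqrt E+D\big)^2 .
\ee
Hence $|\sqrt{e(a')}-\sqrt{e(a)}|\leq|a'-a|/\sqrt2$. In particular $e(a)\leq\frac12(a-a_-)^2$, which with (\ref{lower}) gives the stated limit. \qed
\bigskip

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The constant $m_*$ in theorem \ref{thm2} cannot be increased. At fixed $\ell$, lemma \ref{semi} holds for every $\beta$. So the spectrum converges to the union of the $n$ free spectra, and $E_{n+1}(\ell)\to m_*$ as $g\to0$.

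\item Proposition \ref{prop} makes no assumption on the parities of the $n$ low states. The signs $\mathrm{sgn}\det m_i$ may cancel in the index. They do not cancel in $I$, because the order parameter carries the same signs.

\item We have not shown that the cubic model has only one transition point, nor that the broken phase contains a massless Goldstone fermion. Our results concern the spectrum and the energy density; infinite volume correlation functions are not constructed here.
\end{enumerate}

\begin{appendix}

\section{Norms and Pfaffians} \label{A}

We use three facts from \cite{Sim05}.
\begin{itemize}
\item The eigenvalues of a compact operator satisfy $\sum|\lambda_j(K)|^r\leq\|K\|_r^r$.
\item The regularized determinant $\det_3(1+K)=\prod_j(1+\lambda_j)e^{-\lambda_j+\lambda_j^2/2}$ is an entire function on the Schatten class of order three. It vanishes exactly when $1+K$ is not invertible.
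\item For $s\geq2$, a Fourier multiplier $\omega$ and a function $f$ satisfy $\|\omega(-i\nabla)f\|_s\leq C\|\omega\|_{\ell^s}\|f\|_{L^s}$. On a torus, as on the plane, this follows by interpolation between $s=2$ and $s=\infty$.
\end{itemize}

Let $f$ be a function on $T$ and let $f_j$ be its part with $2^j\leq\la k\ra<2^{j+1}$. Then
\be \label{KSS}
\|f\|_*\leq C\|f\|_{L^r},\qquad\|f\|_*\leq C\sum_{j\geq0}2^{-j(\frac12-\frac1r)}\|f_j\|_{L^r}.
\ee
For the first bound, write $f$ as a product of two functions of modulus $|f|^{1/2}$. Apply the third fact to each with $s=2r$, and note that $\la k\ra^{-1/2}\in\ell^{2r}$. For the second, in $J^{-1}f_jJ^{-1}$ at least one of the two momenta has $\la k\ra\geq2^{j-1}$. The $\ell^{2r}$ norm of $\la k\ra^{-1/2}$ on that set is at most $C2^{-j(\frac12-\frac1r)}$.

Next we construct $\Pf$. The operator $J\cD_0^{-1}J$ is bounded, so $\|K(B)\|_r\leq C(1+\|B\|_*)$. For $2\leq r\leq3$ we have $|(1+\lambda)e^{-\lambda+\lambda^2/2}|\leq e^{C|\lambda|^r}$. Hence the proposed value of $\Pf(B)^2$ in (\ref{pf}) is entire in $B$ and bounded by $\exp(C+C\|B\|_*^r)$.

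Let $B_\Lambda$ be the compression of $B$ to space-time momenta $|k|\leq\Lambda$. On these modes $\cD(B_\Lambda)$ and $\cD_0$ are finite skew-symmetric forms. So $\det(1+K(B_\Lambda))$ is the square of a ratio of ordinary Pfaffians, and the remaining factors in (\ref{pf}) are exponentials of polynomials. This defines an entire square root $\Pf(B_\Lambda)$ equal to one at $B=\Pi$. These functions of $B$ are bounded on bounded sets, uniformly in $\Lambda$. Near $B=\Pi$ they converge to the principal square root, since $\|B_\Lambda-B\|_*\to0$. By Vitali's theorem on complex lines they converge everywhere, and the limit is an entire function satisfying (\ref{pf}). Regularized Pfaffians of this kind appear in \cite{JLW89}.

\section{The free model} \label{B}

Let $V(\phi)=m\phi$ with $m$ symmetric and invertible. An orthogonal transformation of all the fields diagonalizes $m$ and preserves $\Gamma$. So it suffices to take $N=1$.

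There is one bose oscillator for each retained $k\in(2\pi/\ell)\bbZ$. There is one fermi oscillator for each retained $k$ in the same set if $\si_1=+$, and in $(2\pi/\ell)(\bbZ+\frac12)$ if $\si_1=-$. The frequencies are $\omega_\ka(k)=(k^2+m^2\rho(k/\ka)^2)^{1/2}$. As $m$ varies, the parity of the ground state can change only through the fermi mode $k=0$, whose Hamiltonian is linear in $m$. So this parity is $\mathrm{sgn}\,m$ for $H$ and $+1$ for $H'$.

The ground state energy $E_0$ of $H$ is zero. For $H'$, with $f_\ka(k)=\omega_\ka(k)-|k|$ and $\hat f(x)=\int f(k)e^{ikx}dk$, Poisson summation gives
\be
E_0=-\frac\pi{4\ell}+\frac12\sum_{j\in\bbZ}(-1)^jf_\ka(\pi j/\ell)=-\frac\pi{4\ell}+\frac\ell{2\pi}\sum_{j\ \mathrm{odd}}\hat f_\ka(j\ell).
\ee
Let $\omega=(k^2+m^2)^{1/2}$. The measures $f_\ka''$ converge in total variation to $m^2\omega^{-3}dk-2\delta$. So $x^2\hat f_\ka(x)\to2-2|mx|K_1(|mx|)$ uniformly, where $K_1$ is the modified Bessel function. The constant $2$ cancels $-\pi/4\ell$, and
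\be \label{E0}
\lim_{\ka\to\infty}E_0=-\frac1\pi\sum_{j\ \mathrm{odd}}\frac{|m|K_1(|mj|\ell)}{|j|}.
\ee
Therefore, with the limiting values of $E_0$,
\be \label{prod}
Z_m^\si=\pm e^{-\beta E_0}\prod_{\mathrm{fermi}}\big(1-\si_2e^{-\beta\omega-i\tau k}\big)\Big/\prod_{\mathrm{bose}}\big(1-e^{-\beta\omega-i\tau k}\big).
\ee
The sign is $\mathrm{sgn}\,m$ for $\si=(+,+)$ and is $+$ otherwise. This expression is nonzero and even in $\tau$. For $N$ components it gives $Z_m^{++}=\mathrm{sgn}\det m$.

Now take $\tau=0$. Expand the logarithms in (\ref{prod}) and apply Poisson summation, using $\int e^{ikx-t\omega}dk=2t|m|K_1(|m||z|)/|z|$ for $t>0$. With $z=(j\ell,j'\beta)$ the result is
\be
\log|Z^\si_m|=\frac{\ell\beta}{2\pi}\sum_{(j,j')\neq(0,0)}\big(1-\si_1^j\si_2^{j'}\big)\frac{|m|K_1(|m||z|)}{|z|},
\ee
where the terms with $j'=0$ come from (\ref{E0}). This is symmetric under the interchange of $(\ell,\si_1)$ and $(\beta,\si_2)$. Since $K_1(x)\sim(\pi/2x)^{1/2}e^{-x}$, it also shows that for $\si\neq(+,+)$, $L\geq1$ and $\ell,\beta\in[L,3L]$,
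\be \label{freebound}
|Z_{m_i}^\si-1|\leq CL^{1/2}e^{-m_*L}.
\ee

\end{appendix}

\end{document}
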